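# The Bit Complexity of Convex Optimization with First-order Oracles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, how many bits of first-order information deterministic convex optimization requires. The algorithm may ask *any* yes/no question about the function value, subgradient or separating hyperplane at a point of its choice. In dimension $d$, the number of questions needed is $\Theta(d^2\ell\min\{\ell,\log d\})$, where $\ell$ is the usual logarithmic accuracy parameter. With $n$ additional binary variables, this is multiplied by $2^n$. The lower bound proves conjectures of Basu, Jiang, Kerger and Molinaro and of Basu, Kerger and Molinaro. At high accuracy, an optimal method needs $\Theta(\log d)$ bits per coordinate of each subgradient, however small the target error. Our construction also shows that $\Omega(d^2\log(1/\varepsilon))$ exact function values are needed, which is within a factor $\log d$ of Protasov's method.

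## 1. Introduction

An algorithm for a general optimization problem must learn about its instance before it can report a good solution. We consider problems of the form

$$\min\{f(u,x):(u,x)\in C\cap(\mathbb Z^n\times\mathbb R^d)\},\tag{1}$$

where $f$ is a convex function and $C$ is a closed convex set. The case $n=0$ is classical convex optimization. The standard way to learn about $(f,C)$ is a *first-order oracle*, which reports function values, subgradients and separating hyperplanes. For $n=0$ and small $\varepsilon$, the optimal number of oracle calls is $\Theta(d\log(1/\varepsilon))$ [13].

That count treats a vector of real numbers as one unit of information, although only finitely many of its bits can be computed or transmitted. Kerger, Molinaro, Jiang and Basu [10] showed that every first-order algorithm can be run on approximate answers. Rounding the answers and applying their transfer theorem to a cutting-plane method solves the continuous problem with about $d^2\log^2(d/\varepsilon)$ bits.

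This leaves open how much information is really needed. A solution is described by only $O(d\log(1/\varepsilon))$ bits. An algorithm could choose its own encoding of each answer, adapt it to everything it has learned, and stop reading when it likes. Basu, Jiang, Kerger and Molinaro [3] formalized this freedom as the *general binary oracle* and conjectured that the complexity is still quadratic in $d$.

In this paper we prove the conjecture and find the exact order of the complexity in both the dimension and the accuracy. The lower bound assumes nothing about the algorithm or its encoding except determinism. It therefore limits every possible transfer from exact to finite-precision information, black-box or not.

## 2. Formal statement of results and discussion

We use the parametrization of [3]. Let $R\ge1$, $0<\rho\le R$ and $0<\varepsilon\le MR$. A *cube* is an $\ell_\infty$ ball, and the *fiber* of $u\in\mathbb Z^n$ is $\{u\}\times\mathbb R^d$. Let $\mathcal I$ be the family of feasible instances of (1) such that:

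- $C\subseteq[-R,R]^{n+d}$;
- for every integer $u\in[-R,R]^n$, the function $f(u,\cdot)$ is $M$-Lipschitz on $[-R,R]^d$ with respect to $\|\cdot\|_\infty$;
- the fiber of every optimal solution contains a $d$-dimensional cube of radius $\rho$ that lies in $C$.

For $n\ge1$, let $\mathcal I^{01}\subseteq\mathcal I$ consist of the instances that have an optimal solution with $u\in\{0,1\}^n$ and satisfy $|f|\le2MR$ on $\{0,1\}^n\times[-R,R]^d$. For $n=0$, let $\mathcal I^{01}=\mathcal I$. An *$\varepsilon$-solution* is a feasible point of value at most $\mathrm{OPT}+\varepsilon$. We write

$$\ell=\log_2\frac{MR}{\varepsilon}+\log_2\frac R\rho .$$

**Definition 1.** The *first-order information* at a point consists of the value of $f$, a subgradient of $f$, and a separator. The separator is $0$ if the point lies in $C$. Otherwise it is a unit vector that strictly separates the point from $C$. A *binary query* specifies a point of $[-R,R]^{n+d}$ and a Boolean function $h$. Its answer is the value of $h$ on the first-order information at that point.

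Algorithms are deterministic and adaptive, with unlimited time and memory. As in [4], they must succeed whichever valid subgradient and separator the oracle attaches to each point. We take $h$ to be Borel.¹

**Theorem 1.** *There is an absolute constant $c_0$ such that the following holds for all $n\ge0$, $d\ge c_0$ and $\ell\ge c_0$.*

*(a) Every algorithm that finds an $\varepsilon$-solution of each instance in $\mathcal I^{01}$, and hence every such algorithm for $\mathcal I$, makes*
$$\Omega\big(2^n d^2\,\ell\,\min\{\ell,\log d\}\big)$$
*binary queries in the worst case.*

*(b) There is an algorithm for $\mathcal I^{01}$ that makes $O\big(2^nd^2\,\ell\,\min\{\ell,\log d\}\big)$ binary queries.*

The two summands of $\ell$ are hard separately. We prove (a) for unconstrained instances, where $C=[-R,R]^{n+d}$, with $\log(MR/\varepsilon)$ in place of $\ell$. We also prove it for feasibility instances, where $f=0$, with $\log(R/\rho)$ in place of $\ell$.

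To illustrate the theorem, consider the Euclidean setting of [10].

**Corollary 2.** *Let $d$ be sufficiently large and $MR/\varepsilon\ge d$. Minimizing a convex function that is $M$-Lipschitz in the Euclidean norm, over the Euclidean ball of radius $R$ and to error $\varepsilon$, takes*
$$\Theta\big(d^2\log d\,\log(MR/\varepsilon)\big)$$
*binary queries. The lower bound holds for every rule by which the oracle selects subgradients.*

A method that keeps the optimal number $O(d\log(MR/\varepsilon))$ of oracle calls must therefore read $\Omega(\log d)$ bits per coordinate on average. Conversely, that many bits suffice for every $\varepsilon$. Rounding followed by the transfer theorem of [10] uses $O(d^2\ell(\ell+\log d))$ bits. By Theorem 1, this bound has the optimal order exactly when $\ell=\Theta(\log d)$.

¹ *For Theorem 1 this costs nothing. A strategy involves only finitely many functions $h$. The uniform measure used in Section 3 can be extended to finitely many additional sets, and the proof works with the extension.*

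### 2.1. Allowing exact function values

An exact function value contains infinitely many bits, so Theorem 1 does not apply to derivative-free methods. The construction behind it does.

**Theorem 3.** *Let $d$ be sufficiently large and $MR/\varepsilon\ge\sqrt d$. Every deterministic algorithm that finds an $\varepsilon$-solution of each unconstrained instance in $\mathcal I^{01}$ from exact function values makes $\Omega\big(2^nd^2\log(MR/\varepsilon)\big)$ evaluations in the worst case.*

For $n=0$, Protasov's method [14] uses $O(d^2\log d\,\log(MR/\varepsilon))$ evaluations. Thus the dependence on $\varepsilon$ is optimal, and the remaining gap is $\log d$.

### 2.2. Relation to existing work

*General binary queries.* The lower bound in [3] is $\tilde\Omega(2^n\max\{d^{8/7},d\ell\})$. It is derived from the memory–query tradeoff of Marsden, Sharan, Sidford and Valiant [11]. The same reduction applied to the recent tradeoff of Menart, Nikolov and Shamir [12] gives $\tilde\Omega(d^{1.6})$. To our knowledge this was the best bound for function minimization. For feasibility with small $\rho$, Blanchard's tradeoffs [5] give $d^{2-o(1)}$ in the same way. The upper bound in [3] for $n=0$ is $O(d^2(\ell+\log d)^2)$.

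*Restricted queries.* Basu, Kerger and Molinaro [4] proved quadratic lower bounds for feasibility when queries concern one coordinate or one inner product of the separator. They conjectured that optimization needs $\Omega(2^nd^2\log(MR/(\varepsilon\rho)))$ queries to either of their one-bit oracles. Theorem 1 proves this for all large $d$ and $\ell$, with an extra logarithmic factor and for arbitrary questions. Tsitsiklis and Luo [17] study bit complexity in a two-party model. Lower bounds for compressed stochastic gradients [1] rely on oracle noise, which is absent here.

*Function values.* Kerger [9] proved an $\Omega(2^nd^2/\log d)$ lower bound for exact values. Zhang, Zhang, Qi and Lin [18] proved $\Omega(d^2/\log d)$ for randomized algorithms. Neither bound keeps growing as $\varepsilon\to0$. Theorem 3 gives the bound that [4] asked about for this oracle.

*Techniques.* We borrow several ideas.

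- Affine pieces that combine a known coordinate with an unknown slope in a second block of variables appear in [9], as does the slicing adversary of Appendix B.
- Nested rescaled phases go back to [13], and wall functions appear in [6].
- Keeping new affine pieces below earlier answers is the mechanism of [10].
- The lifting to integer variables follows [3].
- Lemma 5 uses superadditivity of information as in [2], in the spirit of correlation rounding [15].
- The upper bound combines the center-of-gravity method with shallow cuts [13] and standard nets.

The main new ingredients are Lemma 5, the argument of Lemma 7, and a way to chain phases that loses only a constant factor of accuracy per phase.

We make no claim about randomized algorithms. For general integer variables, beyond $\mathcal I^{01}$, we prove only the lower bound.

Section 3 proves the continuous lower bound and Section 4 gives the algorithm. The Appendix treats integer variables, constraints and exact values.

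## 3. Lower bound for Lipschitz functions

In this section $n=0$ and there are no constraints. A query is a point $x\in\mathbb R^d$ together with a Boolean function of the value and the subgradient at $x$.

**Theorem 4 (Resisting function).** *There are absolute constants $c,c_1>0$ with the following property. Let $d\ge c_1$, $\Gamma=MR/\varepsilon\ge c_1$, and*
$$N=\lfloor c\,d^2\log\Gamma\,\min\{\log\Gamma,\log d\}\rfloor .$$
*For every strategy making $N$ binary queries, there is a maximum $f$ of finitely many affine functions such that:*

1. *$f$ is $M$-Lipschitz with respect to $\|\cdot\|_\infty$;*
2. *when the strategy is run on $f$, the function is differentiable and positive at every queried point;*
3. *$f(o)<-\varepsilon$ for some $o\in[-R/2,R/2]^d$.*

Treating the output as a last query, Theorem 4 gives the lower bound for unconstrained continuous problems. By differentiability, the oracle's choice of subgradients is irrelevant.

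We construct $f$ in $\Theta(\log\Gamma)$ phases. Within a phase, we let the strategy interact with a maximum of many independent random affine functions. We then keep the few functions that it has located accurately, and replace the rest by functions that are very negative at the next center.

The difficulty is to make these replacements without changing any answer. Revealing which function is largest at each query would permit this. However, it can cost $\log d$ bits per query, and we would lose that factor. We reveal only a *threshold* between the two largest values.

### 3.1. Revealing thresholds at constant cost

**Lemma 5.** *Let $\psi_1,\dots,\psi_m$, with $m\ge2$, be independent random affine functions. A deterministic strategy chooses points $x_1,\dots,x_T$. After choosing $x_t$ it receives a bit $\beta_t$, which is any measurable function of $\psi_1,\dots,\psi_m$ and the earlier bits. Suppose that each $\psi_i(x)$ has an atomless distribution at every point $x$ the strategy can choose.*

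*Then there are bits $b_1,\dots,b_T$ and reals $y_1,\dots,y_T$ such that the following event has probability at least $e^{-60T}$: for every $t$, we have $\beta_t=b_t$, and exactly one $i$ satisfies $\psi_i(x_t)>y_t$.*

A threshold is expensive to describe when the two largest values are nearly tied. In that case it carries the same information about *two* of the functions. Independence limits how often this can happen.

*Proof.* Entropies are in nats. We define finite-valued random variables $Y_t$ and write $\Pi_t=(Y_1,\beta_1,\dots,Y_t,\beta_t)$.

**The variable $Y_t$.** Condition on a value of $\Pi_{t-1}$ of positive probability. This fixes $x_t$. The values $X_i=\psi_i(x_t)$ are still atomless and almost surely distinct. Put
$$G(y)=\sum_i\Pr[X_i>y],\qquad U_i=G(X_i).$$
The function $G$ is continuous and nonincreasing, and the laws of the $U_i$ add up to Lebesgue measure on $[0,m]$. Almost surely no $X_i$ lies in a nondegenerate interval on which $G$ is constant, so the $U_i$ are distinct. Let $V<V'$ be the two smallest.

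Choose $s^*\ge1$ with $\Pr[V'-V<2^{1-s^*}]\le1/(2T)$. Let $S$ be the least $s\ge0$ for which $V$ and $V'$ lie in different dyadic intervals of length $2^{-s}$, capped at $s^*$. Let $Y_t$ be the dyadic interval of length $2^{-S}$ that contains $V$, and let $K=\lfloor V\rfloor$. Both $S$ and $K$ are determined by $Y_t$.

Call the step *successful* if $S<s^*$. This has probability at least $1-1/(2T)$. In a successful step, the right endpoint $v$ of $Y_t$ satisfies $V<v<V'$ almost surely. Choose $y_t$ with $G(y_t)=v$. Then exactly one $X_i$ exceeds $y_t$.

**Its entropy.** At most $2^S$ intervals have given $(K,S)$. So the sum of $e^{-K/2}2^{-4S/3}$ over all possible intervals is at most
$$(1-e^{-1/2})^{-1}(1-2^{-1/3})^{-1}<e^{2.6}.$$
Gibbs' inequality gives
$$H(Y_t)\le\tfrac23\,\mathbb E[K+2S\ln2]+2.6.\tag{2}$$

**Its information.** Let $\lambda$ be the sum of the conditional densities of the $U_i$ given $Y_t$. Let $\varphi(a)=a\ln a-a+1\ge0$. The unconditional densities add up to $1$, and $\int\lambda=m$. The log-sum inequality therefore gives
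$$\sum_iI(U_i;Y_t)\ge\mathbb E\int_0^m\lambda\ln\lambda=\mathbb E\int_0^m\varphi(\lambda).$$
On $[0,K)$ we have $\lambda=0$, which contributes $K$ to the last integral. If $S\ge1$, the dyadic parent of $Y_t$ lies in $[K,K+1)$, has length $2^{1-S}$, and contains both $V$ and $V'$. Hence $\lambda$ has integral at least $2$ on it. By Jensen's inequality, the parent contributes at least
$$2^{1-S}\varphi(2^S)\ge2S\ln2-2 .$$
It follows that $\sum_iI(U_i;Y_t)\ge\mathbb E[K+2S\ln2]-2$.

Combine this with (2), apply data processing, and average over $\Pi_{t-1}$. We obtain
$$H(Y_t\mid\Pi_{t-1})\le\tfrac23\sum_iI(\psi_i;Y_t\mid\Pi_{t-1})+4 .$$

**Summing over the steps.** Each $\beta_t$ adds at most $\ln2$ to the entropy. By the chain rule and the independence of the $\psi_i$,
$$H(\Pi_T)\le\tfrac23\sum_iI(\psi_i;\Pi_T)+5T\le\tfrac23\,I(\psi_1,\dots,\psi_m;\Pi_T)+5T\le\tfrac23H(\Pi_T)+5T .$$
Thus $H(\Pi_T)\le15T$. By Markov's inequality, the values of $\Pi_T$ that have probability below $e^{-60T}$ have total probability at most $1/4$. All steps are successful with probability at least $1/2$. So some value of $\Pi_T$ has probability at least $e^{-60T}$ and only successful steps. It determines the required $b_t$ and $y_t$. ∎

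### 3.2. One phase

We may assume $d=2k$, by ignoring one coordinate if necessary. Set
$$q=128,\qquad\Lambda=\min\{k^{1/4},\Gamma^{1/2}\},\qquad T=\Big\lfloor\frac{k^2\ln\Lambda}{1000}\Big\rfloor,\qquad W=\Big[-\frac\Lambda k,\frac\Lambda k\Big]^k .$$
Let $L$ be the largest integer with $8q^{2L}\le\Gamma^{1/2}$. We take $c_1$ large enough that $\Lambda\ge400$, $L\ge1$, and the estimates below that need large $k$ hold. For small enough $c$ we have $LT\ge N$, so we may pad the strategy to $LT$ queries.

Since $\Lambda^2/k\le k^{-1/2}$, Hoeffding's inequality gives
$$\Pr_{w}\big[|\langle w,z\rangle|>s\|z\|_\infty\big]\le2e^{-s^2\sqrt k/2},\qquad\Pr_{\Delta}\big[|\langle w,\Delta\rangle|>s\big]\le2e^{-s^2\sqrt k/2}.\tag{3}$$
In the first bound, $z$ is fixed and $w$ is uniform in $W$. In the second, $w\in W$ is fixed and $\Delta$ is uniform in $[-1,1]^k$.

We also use the Blaschke–Santaló inequality [16]. It states that every convex body $B\subset\mathbb R^k$ has an interior point $w_B$ with
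$$\operatorname{vol}(B)\,\operatorname{vol}\big((B-w_B)^\circ\big)\le\kappa_k^2\le(2\pi e/k)^k,$$
where $\kappa_k$ is the volume of the Euclidean unit ball and $^\circ$ denotes the polar.

**Lemma 6.** *Let $D\subseteq W$ satisfy $\operatorname{vol}D\ge\frac12\Lambda^{-k/2}\operatorname{vol}W$. There is a point $w_D\in W$ such that, with probability at least $1-2^{1-k}$ over a uniform $\Delta\in[-1,1]^k$, the set $\{w\in D:\langle w-w_D,\Delta\rangle<-2\}$ has positive volume.*

*Proof.* Let $B\subseteq W$ be the convex hull of the support of Lebesgue measure restricted to $D$, and let $w_D=w_B$. Then $\operatorname{vol}B\ge\frac12(2\sqrt\Lambda/k)^k$.

If the set in the statement is null, then $\langle w-w_B,\Delta\rangle\ge-2$ on $B$. This means $-\Delta/2\in(B-w_B)^\circ$. The probability of that event is at most
$$\operatorname{vol}\big((B-w_B)^\circ\big)\le2\big(\pi e/\sqrt\Lambda\big)^k\le2^{1-k}.\qquad∎$$

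**The pieces.** For $p\in\mathbb R^k$ define
$$a_0(p)=-\frac1k\sum_{j=1}^kp_j,\qquad a_j(p)=p_j\quad(1\le j\le k).$$
Then $|a_j(p)|\le\|p\|_\infty$ and $\max_ja_j(p)\ge0$ for every $p$. Nevertheless, any small set of these forms can be made negative together. Given $J\subseteq\{0,\dots,k\}$ with $|J|\le k/4$, let $s_J\in\{-1,1\}^k$ equal $-1$ exactly on $J\setminus\{0\}$. Then
$$a_j(s_J)\le-\tfrac12\qquad\text{for all }j\in J.\tag{4}$$

Phase $i\in\{0,\dots,L-1\}$ has a center $o_i$ and local coordinates
$$v_i(x)=q^i(x-o_i)=(p_i(x),z_i(x))\in\mathbb R^k\times\mathbb R^k .$$
It uses two kinds of affine functions:

- *wall pieces* $q^{-2i}\big(\tfrac18\pm v_i(x)_j-\omega\big)$, where $1\le j\le d$ and $\omega\in[2,3]$;
- *hidden pieces* $\psi_{j,w}(x)=q^{-2i}\big(\tfrac18+a_j(p_i(x))+\langle w,z_i(x)\rangle\big)$, with *type* $j\in\{0,\dots,k\}$ and *slope* $w\in W$.

The decision tree of the strategy is finite. Let $Q$ be the finite set of all points queried in it. A finite family of affine functions is *generic* if its members take distinct values at each point of $Q$. The maximum of a generic family is differentiable on $Q$.

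**Lemma 7.** *Fix the answers given before phase $i$. Let $\mathcal F$ be a nonempty generic family. Let $P=-P\subseteq W$ have positive volume, and suppose $z_i(x)\ne0$ for all $x\in Q$. Then there are:*

- *answers $b_1,\dots,b_T$ to the next $T$ queries;*
- *at most $k/4$ "pinned" hidden pieces with slopes in $P$, which together with $\mathcal F$ form a generic family;*
- *at most $T$ "loose" pairs $(j,D)$ with $D\subseteq P$ and $\operatorname{vol}D\ge\Lambda^{-k/2}\operatorname{vol}P$.*

*They have the following property. Let $\mathcal G$ consist of the pinned pieces and, for each loose pair, one piece $\psi_{j,w}$ with $w\in D$. If $\mathcal F\cup\mathcal G$ is generic, then its maximum gives the answers $b_1,\dots,b_T$ and is at least $q^{-2i}/8$ at the $T$ queried points.*

*Proof.* Let $F=\max\mathcal F$. Draw $k^3$ hidden pieces of each type, with independent slopes uniform in $P$. This gives $m=(k+1)k^3$ pieces, which almost surely form a generic family together with $\mathcal F$.

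Run the next $T$ queries on the maximum of this whole family, and apply Lemma 5 to the $m$ random pieces. We obtain answers $b_t$, the corresponding points $x_t$, thresholds $y_t$, and an event $E$ with
$$\Pr[E]\ge e^{-60T}>\Lambda^{-k^2/16}.\tag{5}$$
We remove the nongeneric outcomes from $E$.

**The thresholds are high.** Suppose $y_t<q^{-2i}/8$ for some $t$. Choose a type $j$ with $a_j(p_i(x_t))\ge0$. By the symmetry of $P$, each piece of that type exceeds $y_t$ at $x_t$ with probability at least $1/2$, independently. On $E$, at most one does. Hence $\Pr[E]\le(k^3+1)2^{-k^3}$, contradicting (5). So $y_t\ge q^{-2i}/8$ for all $t$.

**Admissible pieces.** Say that a hidden piece $\psi$ *covers* $t$ if $\psi(x_t)>y_t$. Call $\psi$ *admissible* if:

- its slope is in $P$ and $\mathcal F\cup\{\psi\}$ is generic;
- $\max\{F,\psi\}$ gives the answer $b_t$ to query $t$, for every $t$ that $\psi$ covers.

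On $E$, all $m$ random pieces are admissible. Indeed, a piece covering $t$ is the unique largest random piece at $x_t$, so $\max\{F,\psi\}$ agrees with the full maximum near $x_t$.

Conversely, let $\mathcal G$ be any finite family of admissible pieces that covers every $t$, with $\mathcal F\cup\mathcal G$ generic. The member $\psi$ of $\mathcal G$ that is largest at $x_t$ covers $t$. Near $x_t$, the maximum of $\mathcal F\cup\mathcal G$ equals $\max\{F,\psi\}$. It therefore gives the answer $b_t$, and its value exceeds $y_t$. So it remains only to cover every $t$ by pinned pieces and loose pairs.

**Covering the queries.** Let $D_{t,j}$ be the set of slopes of admissible pieces of type $j$ that cover $t$. Call $t$ *loose* if $\operatorname{vol}D_{t,j}\ge\Lambda^{-k/2}\operatorname{vol}P$ for some $j$. For each loose $t$, take one such $(j,D_{t,j})$ as a loose pair.

Call a piece *rare* if it is admissible and covers some $t$ that is not loose. The random pieces are rare independently, each with probability at most $T\Lambda^{-k/2}$. For large $k$ we have $mT\le\Lambda^{k/4}$. So more than $k/4$ of them are rare with probability at most
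$$\big(mT\Lambda^{-k/2}\big)^{k/4}\le\Lambda^{-k^2/16}<\Pr[E].$$
Some outcome in $E$ therefore has at most $k/4$ rare pieces. Pin these pieces. They cover every $t$ that is not loose. ∎

### 3.3. Chaining the phases

Start with $\mathcal F=\emptyset$. Choose $o_0$ with $\|o_0\|_\infty\le1/2$ such that $z_0(x)\ne0$ on $Q$.

> **Procedure 1.** For $i=0,\dots,L-1$:
>
> 1. Add to $\mathcal F$ one wall piece for each coordinate and sign. Choose the offsets $\omega$ so that $\mathcal F$ stays generic.
> 2. Let $P$ be the set of $w\in W$ such that $|\langle w,z_i(x)\rangle|\le r\|z_i(x)\|_\infty$ for each $1\le r\le i$ and each point $x$ queried in phase $i-r$.
> 3. Apply Lemma 7 to fix the next $T$ answers, the pinned pieces and the loose pairs. Let $J$ be the set of pinned types, and put $s_i=s_J$.
> 4. Choose $\Delta_i\in[-1,1]^k$ and set $o_{i+1}=o_i+q^{-i}(s_i,\Delta_i)$, so that:
>    - (a) $|\langle w,\Delta_i\rangle|\le1/8$ for every pinned slope $w$, and for $w=w_D$ for every loose pair;
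>    - (b) $\{w\in D:\langle w-w_D,\Delta_i\rangle<-2\}$ has positive volume for every loose pair;
>    - (c) $|\langle w,\Delta_i\rangle|\le r$ for the slope $w$ of every hidden piece added in phase $i-r$, for $1\le r\le i$;
>    - (d) $z_{i+1}(x)\ne0$ on $Q$.
> 5. Add the pinned pieces to $\mathcal F$. For each loose pair, add one piece of its type with slope in the set from (b), keeping $\mathcal F$ generic.

Every step can be carried out. In Step 2, the set $P$ is symmetric and convex. By (3), it misses at most a fraction $\sum_{r\ge1}2Te^{-r^2\sqrt k/2}\le1/2$ of $W$. So Lemma 6 applies to every loose pair.

A phase has at most $k^5$ pinned pieces and loose pairs in total. By (3) and Lemma 6, a uniform $\Delta_i$ violates one of (a)–(d) with probability at most
$$k^5\Big(2e^{-\sqrt k/128}+2^{1-k}+\sum_{r\ge1}2e^{-r^2\sqrt k/2}\Big)<1 .$$
These estimates do not depend on $L$. Finally, genericity excludes only a null set at each choice in Steps 1 and 5.

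Let $f_0$ be the maximum of the final family. Note that $\|o_{i+r}-o_i\|_\infty\le2q^{-i}$ for all $r\ge0$, and that $\|o_L\|_\infty\le2$.

**Lemma 8.** *The function $f_0$ gives all $LT$ answers. It is positive and differentiable at all queried points.*

*Proof.* Let $x$ be queried in phase $i$, and put $\nu=\|v_i(x)\|_\infty$. At the end of that phase, $\max\mathcal F$ gives the chosen answer. By Lemma 7 and the wall pieces, its value at $x$ is at least
$$q^{-2i}\big(\tfrac18+\max\{0,\nu-3\}\big).\tag{6}$$

Now consider a piece of phase $i+r$ with $r\ge1$. We have $\|v_{i+r}(x)\|_\infty\le q^r(\nu+2)$. By Step 2 for hidden pieces, and directly for wall pieces, its value at $x$ is at most
$$q^{-2i-2r}\big(\tfrac18+(1+r)q^r(\nu+2)\big)\le q^{-2i}\,\frac{3(\nu+2)}{128}\le q^{-2i}\Big(\frac{15}{128}+\frac3{128}\max\{0,\nu-3\}\Big).$$
This is strictly below (6). Later pieces therefore do not change the function near $x$. Differentiability follows from genericity. ∎

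**Lemma 9.** *We have $f_0(o_L)<-q^{-2L}$.*

*Proof.* In the coordinates of phase $i$,
$$v_i(o_L)=\sum_{r=0}^{L-1-i}q^{-r}(s_{i+r},\Delta_{i+r}).$$
This vector has $\ell_\infty$ norm at most $128/127$. So every wall piece of phase $i$ is at most $-q^{-2i}/8$ at $o_L$.

Consider a hidden piece $\psi_{j,w}$ of phase $i$. If it is pinned, then (4) and (a) give
$$a_j(s_i)+\langle w,\Delta_i\rangle\le-\tfrac12+\tfrac18=-\tfrac38 .$$
If it comes from a loose pair, (a) and (b) bound the same quantity by $1+\frac18-2<-\frac38$. For $r\ge1$, condition (c) gives $a_j(s_{i+r})+\langle w,\Delta_{i+r}\rangle\le1+r$. Hence
$$\psi_{j,w}(o_L)\le q^{-2i}\Big(\tfrac18-\tfrac38+\sum_{r\ge1}(1+r)q^{-r}\Big)\le-q^{-2i}/8 .$$
Since $i\le L-1$, the claim follows. ∎

*Proof of Theorem 4.* Every piece has a gradient of $\ell_1$ norm at most $1+\Lambda\le2\Lambda$. Run Procedure 1 on the rescaled strategy, so that its answers are those of
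$$f(x)=\frac{MR}{8\Lambda}\,f_0(4x/R).$$
This function is $M$-Lipschitz, and Lemma 8 gives the second property. The point $o=Ro_L/4$ lies in $[-R/2,R/2]^d$. Since $8\Lambda q^{2L}\le\Gamma$, Lemma 9 gives $f(o)<-\varepsilon$. ∎

## 4. A matching algorithm

We now prove Theorem 1(b). Put $r=\rho\varepsilon/(4MR)$, so that $\log_2(R/r)=\ell+2$.

In any $d$-dimensional normed space, the unit sphere contains a $\delta$-net of size at most $(3/\delta)^d$. Hence $O(d\log(1/\delta))$ binary queries identify a unit vector within $\delta$ of a given normalized vector. The norm may depend on everything learned so far.

> **Procedure 2.** For each $u\in\{0,1\}^n$, set $K=[-R,R]^d$ and repeat the following $\lceil3d(\ell+3)\rceil$ times:
>
> 1. Let $x$ be the centroid of $K$. Ask whether $(u,x)\in C$, and record the point if so.
> 2. Let $g$ be the continuous part of the subgradient if $(u,x)\in C$, and of the separator otherwise. Ask whether $g=0$, and if so move to the next $u$.
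> 3. If $\ell\le\log_2d$, use the norm $\|\cdot\|_1$, with $\delta=r/(4R)$ and $\tau=0$. Otherwise use the norm $\|g\|_K=\max_{y\in K}|\langle g,y-x\rangle|$, with $\delta=\tau=1/(10d)$.
> 4. Learn a unit vector $\tilde g$ within $\delta$ of $g/\|g\|$. Replace $K$ by $\{y\in K:\langle\tilde g,y-x\rangle\le\tau\}$.

Each iteration uses $O(d\min\{\ell,\log d\})$ queries.

**Lemma 10.** *Some recorded point has value at most $\mathrm{OPT}+\varepsilon/2$.*

*Proof.* We first show that each cut multiplies the volume of $K$ by at most $3/4$. By Grünbaum's theorem [8], a halfspace whose boundary passes through the centroid contains at most a $1-1/e$ fraction of $K$. This settles the case $\tau=0$.

In the other case, the range of $\langle\tilde g,y-x\rangle$ over $K$ has length at least $1$. The body $K$ contains the two cones that join any level section to points where this function is extreme. It follows that, for uniform $y\in K$, the density of $\langle\tilde g,y-x\rangle$ is at most $d$. The cut therefore keeps at most a fraction $1-1/e+d\tau<3/4$.

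Now take an optimal solution $(u^*,x^*)$ with $u^*\in\{0,1\}^n$. Contract the feasible cube of radius $\rho$ in its fiber toward $x^*$ by the factor $\varepsilon/(4MR)$. This gives a feasible cube $S$ of radius $r$ on which $f(u^*,\cdot)\le\mathrm{OPT}+\varepsilon/2$. Let $S'$ be the concentric cube of radius $r/2$.

Suppose the lemma is false. Then every iteration for $u^*$ has $\langle g,y-x\rangle<0$ on $S$. In particular $g\ne0$, and we may normalize it. We claim that no cut removes a point $y\in S'$.

- With the norm $\|\cdot\|_1$, we have $\langle g,y-x\rangle\le-r/2$. So $\langle\tilde g,y-x\rangle\le-r/2+2R\delta=0$.
- With the norm $\|\cdot\|_K$, induction gives $y\in K$. So $\langle\tilde g,y-x\rangle\le\delta=\tau$.

Thus $S'\subseteq K$ throughout. But the final volume of $K$ is at most $(3/4)^{3d(\ell+3)}(2R)^d<r^d=\operatorname{vol}S'$, a contradiction. ∎

*Proof of Theorem 1(b).* It remains to select among the $N'=O(2^nd\ell)$ recorded points. Gao, Guibas, Kirkpatrick, Laaser and Saxe [7] show that the minimum of $N'$ numbers from a finite universe $U$ can be found with $O(N'+\log|U|)$ yes/no questions, each about a single number.

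Apply this to the recorded values rounded down to multiples of $\varepsilon/2$, for which $|U|=O(MR/\varepsilon)$. Another $N'$ queries find a point that attains the minimum. By Lemma 10, this point is an $\varepsilon$-solution.

For $n=0$ no bound on $|f|$ was assumed, but all values lie within $2MR$ of the first recorded value. Three queries locate that value modulo $8MR$ in an interval $[a,a+MR)$. Then $(f(x)-a+2MR)\bmod8MR$ lies in $[0,5MR]$ and differs from $f(x)$ by a constant independent of $x$. We use these numbers in place of the values. ∎

*Proof of Corollary 2.* For the lower bound, apply Theorem 4 with $R/\sqrt d$ in place of $R$. A function that is $M$-Lipschitz for $\|\cdot\|_\infty$ is also $M$-Lipschitz for the Euclidean norm, and $\Gamma\ge\sqrt{MR/\varepsilon}\ge\sqrt d$. For the upper bound, rescale to $R=1$ and apply Theorem 1(b) with $C$ the ball, Lipschitz constant $M\sqrt d$, and $\rho=1/\sqrt d$. ∎

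# Appendix

## A. Integer variables and constraints: proof of Theorem 1(a)

**An online adversary.** Call a sequence of $N$ queries and answers *lost* if it is produced by a function with the three properties in Theorem 4. Call a sequence of length at most $N$ *doomed* if every strategy that continues it to length $N$ has a lost continuation. Theorem 4 says that the empty sequence is doomed.

At a doomed sequence of length less than $N$, every query has an answer that keeps the sequence doomed. Otherwise we could combine the escaping strategies for the possible answers into one escaping strategy. So an adversary can answer any $N$ queries online and end with a lost sequence.

**Combining the fibers.** For $\sigma\in\{0,1\}^n$, put
$$\delta_\sigma(u)=\sum_j(1-2\sigma_j)(u_j-\sigma_j).$$
On $[0,1]^n$, this affine function equals $\|u-\sigma\|_1$. Let $\theta(u)$ be the $\ell_1$ distance from $u$ to $[0,1]^n$, and let $\sigma(u)$ be a nearest vertex of that cube. Given $M$-Lipschitz convex functions $f_\sigma$ that are at most $2MR$ on $[-R,R]^d$, define
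$$\phi(u,x)=\max\Big\{-2\varepsilon+10MR\,\theta(u),\ \max_\sigma\big[f_\sigma(x)-10MR\,\delta_\sigma(u)\big]\Big\}.$$
This function is convex, and it is $M$-Lipschitz in $x$.

For $\sigma\ne\sigma(u)$ we have $\delta_\sigma(u)\ge\frac12-\theta(u)$. So for $x\in[-R,R]^d$, the term for such a $\sigma$ is strictly below the first term. This has two consequences.

- The value and a valid subgradient of $\phi$ at $(u,x)$ can be computed from $u$ and the first-order information of $f_{\sigma(u)}$ at $x$. One binary query to $\phi$ is therefore one binary query to $f_{\sigma(u)}$.
- For $u\in\{0,1\}^n$ we have $\phi(u,x)=\max\{-2\varepsilon,f_u(x)\}$. For every other integer $u$ we have $\phi>0$.

**Unconstrained instances.** Suppose an algorithm makes fewer than $2^nN$ queries, counting its output as a last query. Run one online adversary for each $\sigma$, and pass each query to the adversary for $\sigma(u)$.

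When an adversary has answered $N$ queries, call its fiber *exhausted*. Take a function $f$ that witnesses its lost sequence, and set $f_\sigma=\max\{f,\eta\}$. Here $\eta\in(0,MR]$ is smaller than the values of $f$ at the $N$ queried points. This preserves the answers already given. Later queries to that fiber are answered from $f_\sigma$, with a fixed choice of subgradients.

At the end, at least one fiber is not exhausted. Complete the sequence of each such fiber with arbitrary queries, and let $f_\sigma$ be a witnessing function. All the $f_\sigma$ are at most $2MR$ on $[-R,R]^d$, by properties 1 and 3 of Theorem 4.

The instance $(\phi,[-R,R]^{n+d})$ belongs to $\mathcal I^{01}$ and is consistent with all answers. Its optimal value is below $-\varepsilon$. However, $\phi$ is positive at every queried mixed-integer point, including the output. So the algorithm fails. This proves the lower bound with $\log(MR/\varepsilon)$ in place of $\ell$.

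**Feasibility instances.** Use the same construction with $1$ and $\rho$ in place of $M$ and $\varepsilon$, so that $\Gamma=R/\rho$. Take the objective to be zero and
$$C=\{\phi\le0\}\cap[-R,R]^{n+d}.$$
At a queried point with $\phi>0$, a normalized subgradient of $\phi$ strictly separates the point from $C$. Thus a binary query about the separator is a binary query to $\phi$.

The mixed-integer points of $C$ lie in the binary fibers that are not exhausted. Each such fiber contains the cube of radius $\rho$ around its point $o$, because $f_\sigma(o)<-\rho$, $f_\sigma$ is $1$-Lipschitz, and $\rho\le R/2$. So the instance belongs to $\mathcal I^{01}$, and the output is infeasible. This proves the lower bound with $\log(R/\rho)$ in place of $\ell$.

One of the two summands of $\ell$ is at least $\ell/2$. Applying the corresponding bound proves Theorem 1(a). ∎

## B. Exact function values: proof of Theorem 3

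Since $\Gamma\ge\sqrt d$, we now have $\Lambda=k^{1/4}$. We run Procedure 1 with $T=\lfloor k^2/400\rfloor$. Differentiability is not needed, so we drop genericity and condition (d), and condition (b) only needs to hold for one slope in each loose set. It suffices to replace Lemmas 6 and 7. For this we adapt the slicing adversary of Kerger [9].

**Answering the queries of phase $i$.** Keep $T+1$ hidden pieces of each type. Each has a compact convex set $D$ of possible slopes, initially $P$. Volumes are measured in the affine hull of $D$. Let $\delta=k^{-3}$, and let $F=\max\mathcal F$.

At a query $x$, assign a *level* to each piece. If its value at $x$ is constant over $D$, the level is that constant. Otherwise, it is the number that its value exceeds on exactly a $\delta$ fraction of $D$. Select a piece of highest level.

- If its value is constant, let $y$ be that value.
- Otherwise, since $\operatorname{diam}W\le1$, Fubini's theorem gives a value $y$, no smaller than the level, whose slice of $D$ has volume at least $\delta\operatorname{vol}D$. Replace $D$ by this slice.

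For every other piece, keep only the slopes whose value at $x$ is at most $y$. This retains at least a $1-\delta$ fraction of its set. Answer $\max\{F(x),y\}$. Every choice of one slope from each set reproduces all the answers of the phase.

We also have $y\ge q^{-2i}/8$. Indeed, choose a type $j$ with $a_j(p_i(x))\ge0$. Some piece of that type has never been sliced, so it retains at least a fraction $(1-\delta)^T\ge3/4$ of $P$. By the symmetry of $P$, at least a quarter of its remaining slopes satisfy $\langle w,z_i(x)\rangle\ge0$. Its level is therefore at least $q^{-2i}/8$.

**Pinned and loose pieces.** At most $k/4$ pieces are sliced more than $k/100$ times. Pin each of them at an arbitrary remaining slope. Every other piece gives a loose pair $(j,D)$, and there are fewer than $k^5$ pieces in total. A loose set $D$ has dimension $k'=k-s$ with $s\le k/100$, and
$$\operatorname{vol}_{k'}D\ge\tfrac34\cdot\tfrac12\,(2k^{-3/4})^k\,k^{-3s}\ge k^{-0.78k}.$$

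Apply the Blaschke–Santaló inequality in the affine hull of $D$, and let $w_D$ be the resulting point. In the linear space parallel to $D$, the vectors $\Delta'$ with $\min_{w\in D}\langle w-w_D,\Delta'\rangle\ge-2$ form a set of volume at most
$$2^{k'}(2\pi e/k')^{k'}k^{0.78k}\le e^{O(k)}k^{-0.21k}.$$
Every $s$-dimensional section of $[-1,1]^k$ lies in a ball of radius $\sqrt k$. So the projection of a uniform $\Delta\in[-1,1]^k$ onto that space has density at most $\kappa_sk^{s/2}\le6k^{0.005k}$.

Hence some $w\in D$ satisfies $\langle w-w_D,\Delta\rangle<-2$, except with probability $e^{O(k)}k^{-0.2k}\le2^{1-k}$. This is the estimate needed in Step 4 of Procedure 1.

**Conclusion.** Lemma 8, without its differentiability statement, and Lemma 9 now hold with the same proofs. We obtain the analogue of Theorem 4 for $N=LT=\Omega(d^2\log\Gamma)$ exact evaluations. The argument of Appendix A applies equally to real-valued answers, because the value $\phi(u,x)$ is determined by $u$ and $f_{\sigma(u)}(x)$. It multiplies the bound by $2^n$. ∎
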